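\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[top=1.2in,bottom=1.4in,left=1.4in,right=1.4in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Fix}{Fix}
\renewcommand{\paragraph}[1]{\medskip \noindent \textbf{#1. }}

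\title{$C^0$ stability of affine actions of higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer a question of Connell, Islam, Nguyen and Spatzier on perturbations by homeomorphisms of affine actions of higher rank lattices on compact homogeneous spaces. An orientation-preserving affine action with infinite image is topologically stable if and only if it is expansive, and every affine action is stable up to motion along its neutral foliation. The lattice need not be cocompact, and no element need be Anosov. The proof adapts the endpoint maps that Bowden and Mann used for boundary actions in negative curvature. It also gives a global semi-conjugacy theorem for actions with weakly hyperbolic linear data on a nilmanifold.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines which affine actions of higher rank lattices survive a perturbation by homeomorphisms. The same method gives a global theorem on semi-conjugacies to nilmanifolds.

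Throughout, $G$ is the group of real points of a connected, simply connected, semisimple algebraic $\R$-group, all of whose almost simple factors have real rank at least two. We fix a lattice $\Gamma<G$, not necessarily cocompact or irreducible, and a finite symmetric generating set $S$.

\paragraph{1. Stability of affine actions}
Let $H$ be a connected Lie group with Lie algebra $\fh$, let $\Lambda<H$ be a cocompact lattice, and put $M=H/\Lambda$. A diffeomorphism of $M$ is \emph{affine} if it has the form $h\Lambda\mapsto a\theta(h)\Lambda$, where $a\in H$ and $\theta$ is an automorphism of $H$ preserving $\Lambda$. Its \emph{linear part} is the automorphism $\Ad(a)\circ d\theta$ of $\fh$. Actions of $\Gamma$ by affine maps are the basic volume-preserving examples of the Zimmer program. Their local rigidity under smooth perturbations was established through work of Hurder \cite{Hu}, Katok--Lewis \cite{KL}, Margulis--Qian \cite{MQ} and others, and in general by Fisher--Margulis \cite{FM09}.

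For perturbations by homeomorphisms one has to allow orbits to be blown up, and so one asks for less than a conjugacy. For actions $\rho,\rho_0$ of $\Gamma$ on $M$, write
\[ d(\rho,\rho_0)=\max_{s\in S}\ \sup_{x\in M} d(\rho(s)x,\rho_0(s)x). \]
A \emph{semi-conjugacy} from $\rho$ to $\rho_0$ is a continuous surjection $\varphi\colon M\to M$ with $\varphi\circ\rho(\gamma)=\rho_0(\gamma)\circ\varphi$ for all $\gamma$. We call $\rho_0$ \emph{locally semi-rigid} if every nearby action $\rho$ admits a semi-conjugacy to it. We call it \emph{topologically stable} if, in addition, $\varphi$ can be chosen to tend to the identity as $\rho$ tends to $\rho_0$.

Bowden and Mann \cite{BM} proved this strong form of stability for the fundamental group of a closed negatively curved manifold acting on its sphere at infinity. Their theorem was extended to hyperbolic groups by Mann--Manning--Weisman \cite{MMW}, and to cocompact lattices acting on flag manifolds by Connell--Islam--Nguyen--Spatzier \cite{CINS}; see also \cite{Kim,NW}. All of these are boundary actions, which expand a neighborhood of each point. An affine action preserves volume and never does so. The authors of \cite{CINS} ask in their introduction whether the affine actions treated by Fisher and Margulis are locally semi-rigid.

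The answer depends on the linear part $\pi\colon\Gamma\to\GL(\fh)$ of the action. Call a vector \emph{neutral} if its $\pi(\Gamma)$-orbit is bounded. The neutral vectors form a subalgebra $\fc\subset\fh$. The condition $\fc=0$ is the \emph{weak hyperbolicity} of Margulis and Qian.

\begin{theorem}[Topological stability]\label{thm:stable}
Every affine action $\rho_0$ of $\Gamma$ on $M$ with $\fc=0$ is topologically stable. More precisely, there are $\delta_0,C>0$ such that every $\rho\in\Hom(\Gamma,\Homeo(M))$ with $d(\rho,\rho_0)\le\delta_0$ admits a semi-conjugacy to $\rho_0$ that moves no point by more than $C\,d(\rho,\rho_0)$.
\end{theorem}

The closest earlier result is due to Brown, Rodriguez Hertz and Wang \cite{BRW}. They construct semi-conjugacies, on a finite index subgroup, when $M$ is a nilmanifold and some $\pi(\gamma)$ is hyperbolic. Theorem \ref{thm:stable} has neither restriction. It applies, for example, to $\Gamma$ acting on a compact quotient $G/\Lambda$ by left translations, and to $\SL(n,\Z)$, $n\ge3$, acting by conjugation on the torus $\mathfrak{sl}(n,\R)/\mathfrak{sl}(n,\Z)$. In both examples every $\pi(\gamma)$ has eigenvalue $1$. The arguments of \cite{MQ,FM09} handle such actions by cocycle superrigidity. This needs an invariant measure for $\rho$, which we do not have.

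When $\fc\neq0$, the orbits of the subgroup generated by $\exp\fc$ form the \emph{neutral foliation} of $M$. Theorem \ref{thm:stable} is a special case of the following, which resembles the stability of normally hyperbolic foliations \cite{HPS}.

\begin{theorem}[Stability modulo the neutral foliation]\label{thm:leaf}
For every affine action $\rho_0$ of $\Gamma$ on $M$ there are $\delta_0,C>0$ with the following property. If $\rho\in\Hom(\Gamma,\Homeo(M))$ and $\delta=d(\rho,\rho_0)\le\delta_0$, then there are a continuous surjection $\varphi\colon M\to M$ and continuous maps $c_s\colon M\to\fc$ such that
\[ \varphi(\rho(s)x)=\exp(c_s(x))\,\rho_0(s)\varphi(x),\qquad d(\varphi(x),x)\le C\delta,\qquad |c_s(x)|\le C\delta \]
for all $s\in S$ and $x\in M$.
\end{theorem}

\paragraph{Sharpness}
The correction $c_s$ cannot be removed. An \emph{isometric factor} of an action is a continuous equivariant map to a metric space on which $\Gamma$ acts by isometries.

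\begin{theorem}[Instability]\label{thm:unstable}
Let $\rho_0$ be an orientation-preserving affine action of $\Gamma$ with infinite image and $\fc\ne0$.
\begin{enumerate}
\item The action $\rho_0$ is not topologically stable.
\item Arbitrarily close to $\rho_0$ there are actions all of whose isometric factors are constant. So if $\rho_0$ has a nonconstant isometric factor, it is not locally semi-rigid.
\end{enumerate}
\end{theorem}

For example, the action of $\SL(3,\Z)$ on $\T^3\times S^1$ that is trivial on the circle is not locally semi-rigid. Neither is the translation action of $\Gamma$ on a nontrivial compact connected Lie group through a homomorphism with dense image. Both are locally rigid among smooth actions \cite{FM09}.

\begin{corollary}\label{cor:iff}
An orientation-preserving affine action of $\Gamma$ with infinite image is topologically stable if and only if $\fc=0$, and this holds if and only if the action is expansive.
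\end{corollary}

\paragraph{2. Global semi-conjugacies}
When the model is a nilmanifold, no smallness assumption is needed.

\begin{theorem}\label{thm:global}
Let $H$ be simply connected and nilpotent, and let $\rho_0$ be an action of $\Gamma$ on $H/\Lambda$ by automorphisms, with $\fc=0$. Let $\rho$ be an action of $\Gamma$ by homeomorphisms on a finite connected CW complex $X$, and suppose that it lifts to an action on the universal cover. Then every $\Gamma$-equivariant homomorphism $\pi_1X\to\Lambda$ is induced by a continuous $\Gamma$-equivariant map $X\to H/\Lambda$.
\end{theorem}

Here $\Gamma$ acts on the deck group $\pi_1X$ by conjugation. Results of this form were obtained by Fisher and Whyte \cite{FW} using an invariant measure for $\rho$, and in \cite{BRW} using a hyperbolic element of $\pi(\Gamma)$.

\paragraph{3. Endpoint maps and shadowing}
The positive results rest on one linear statement.

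\begin{theorem}[Linear shadowing]\label{thm:linear}
Let $\pi\colon\Gamma\to\GL(V)$ be a finite-dimensional real representation with no nonzero neutral vector. There is $C_0>0$ with the following property. If $(z_\gamma)_{\gamma\in\Gamma}$ is a family in $V$ with $|z_{s\gamma}-\pi(s)z_\gamma|\le\delta$ for all $s\in S$ and $\gamma\in\Gamma$, then there is a unique $v\in V$ for which $z_\gamma-\pi(\gamma)v$ is bounded, and the bound is at most $C_0\delta$.
\end{theorem}

The strategy is that of Bowden and Mann. They view an orbit of the perturbed action as a leaf of its suspension and follow quasi-geodesics in that leaf out to infinity. They then prove that the endpoint does not depend on the quasi-geodesic, and this common endpoint is the value of the semi-conjugacy. We follow the family $(z_\gamma)$ along rays in Weyl chambers. Each ray determines only one weight component of the vector we are looking for, so our endpoint map is a measurable section of a vector bundle over the Furstenberg boundary. We must show that all these components come from a single vector. In \cite{BM} the corresponding step uses convergence group dynamics. Here we use the walls of the chambers to show that all possible endpoint maps lie in a finite-dimensional space, which we identify with $V$. Only the lowest weight enters the argument, so zero weights cause no difficulty.

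Several ingredients come from elsewhere. The use of singular directions is the higher rank trick of Katok and Spatzier \cite{KS}. Controlling excursions into the cusp by means of \cite{LMR} follows \cite{BRW}. The passage from shadowing to stability is due to Walters \cite{Wa}; for group actions see \cite{OT,CL}. The perturbations in Theorem \ref{thm:unstable} are conjugates of $\rho_0$ and their limits, in the manner of Anosov and Katok \cite{AK}.

\paragraph{Outline}
\begin{itemize}[leftmargin=*]
\item Section \ref{sec:prelim} collects facts on lattices, their representations, and coordinates on $M$.
\item Section \ref{sec:main} constructs the endpoint map and proves Theorem \ref{thm:linear}, followed by Theorems \ref{thm:leaf} and \ref{thm:stable}.
\item Section \ref{sec:examples} builds the perturbations for Theorem \ref{thm:unstable} and deduces Corollary \ref{cor:iff}.
\item Section \ref{sec:global} proves Theorem \ref{thm:global}, and Section \ref{sec:questions} lists what remains open.
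\end{itemize}

\section{Preliminaries}\label{sec:prelim}

We write $B_R\subset\Gamma$ for the ball of radius $R$ in the word metric. An unnumbered constant $C$ may change from line to line.

\subsection{Chambers and excursions into the cusp}\label{sec:chambers}
See \cite{Kn} for the structure theory used here. Fix an Iwasawa decomposition $G=KAU$, with $\fa$ and $\fu$ the Lie algebras of $A$ and $U$. Let $Z$ be the centralizer of $A$ in $K$, and put $P=ZAU$. The groups $G$ and $K$ are connected.

Let $Y_0\in\fa$ be the element on which all simple restricted roots equal $1$. For a simple root $\alpha$, let $Y_\alpha$ be the element on which $\alpha$ vanishes and the other simple roots equal $1$. Each such element $Y$ determines a standard parabolic subgroup $P_Y$, and for $p\in P_Y$ the sequence $e^{-nY}pe^{nY}$, $n\ge0$, is bounded. We have $P_{Y_0}=P$, and we write $P_\alpha$ for $P_{Y_\alpha}$. The quotient $P_\alpha/P$ is a sphere of positive dimension.

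Let $d$ be the left-invariant pseudometric on $G$ pulled back from the symmetric space $G/K$, and define the \emph{depth}
\[ D(g)=\min_{\gamma\in\Gamma}d(\gamma,g). \]
This function is $1$-Lipschitz and left $\Gamma$-invariant. We use two facts.
\begin{itemize}[leftmargin=*]
\item The word metric on $\Gamma$ is quasi-isometric to the restriction of $d$ \cite{LMR}.
\item The measure of $\{D>t\}$ in $\Gamma\backslash G$ decays exponentially in $t$ \cite{KM}.
\end{itemize}
Both are trivial for cocompact lattices. They pass from irreducible lattices to $\Gamma$, which is commensurable with a product of irreducible higher rank lattices.

Right translations preserve the measure on $\Gamma\backslash G$. So the Borel--Cantelli lemma, applied to the points of a lattice in $\fa$, shows that almost every $g\in G$ satisfies
\begin{equation}\label{eq:sublinear}
D(ge^Y)=o(|Y|)\qquad\text{as } Y\to\infty \text{ in }\fa.
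\end{equation}
For $Y=Y_0$ or $Y_\alpha$, put
\[ G_Y=\{g\in G: D(ge^{nY})=o(n)\text{ as }n\to+\infty\}. \]
This Borel set is conull, left $\Gamma$-invariant and right $P_Y$-invariant. Note that a conull, right $P$-invariant subset of $G$ meets $K$ in a conull subset of $K$.

\subsection{Representations}
We use Margulis superrigidity \cite{Ma} in the following form; see \cite[\S3]{FM03}.

\begin{theorem}\label{thm:super}
Every finite-dimensional real representation $\pi\colon\Gamma\to\GL(V)$ can be written as $\pi(\gamma)=\sigma(\gamma)\kappa(\gamma)$. Here $\sigma$ is a continuous representation of $G$, and $\kappa$ is a representation of $\Gamma$ whose image is relatively compact and commutes with $\sigma(G)$.
\end{theorem}

Write $V=V_0\oplus V_1$, where $V_0$ is the space of $\sigma(G)$-fixed vectors and $V_1$ is the sum of the nontrivial irreducible subrepresentations of $\sigma$. Both summands are $\pi$-invariant. Call $v$ \emph{shrinking} if $\inf_\gamma|\pi(\gamma)v|=0$.

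\begin{lemma}\label{lem:shrinking}
The shrinking vectors span $V_1$, and $V_0$ is the set of neutral vectors. For every $L$ there is $R$ such that $\max_{\gamma\in B_R}|\pi(\gamma)v|\ge L|v|$ for all $v\in V_1$.
\end{lemma}

\begin{proof}
Since $\pi$ preserves a norm on $V_0$, shrinking vectors lie in $V_1$. Let $W$ be a nontrivial irreducible summand of $\sigma$, and let $W^+\neq0$ be the sum of the positive eigenspaces of $Y_0$ in $W$. Take $g\in G_{Y_0}$ and $v\in\sigma(g)W^+$. Then $\sigma(ge^{nY_0})^{-1}v$ tends to zero exponentially, and $ge^{nY_0}$ is within distance $o(n)$ of some $\gamma_n\in\Gamma$. Hence $\pi(\gamma_n)^{-1}v\to0$. Since $G_{Y_0}$ is dense, these vectors $v$ span $W$.

The same holds for the dual of $V_1$. A shrinking linear form vanishes on every neutral vector, so $V_1$ contains no nonzero neutral vector. The last assertion follows by compactness of the unit sphere of $V_1$.
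\end{proof}

\subsection{Coordinates on $M$}\label{sec:coords}
Fix an affine action $\rho_0$ with linear part $\pi$, and abbreviate $\rho_0(\gamma)x$ to $\gamma x$. Then
\begin{equation}\label{eq:affine}
\gamma(\exp(v)x)=\exp(\pi(\gamma)v)\,\gamma x\qquad(v\in\fh).
\end{equation}
Write the splitting of Lemma \ref{lem:shrinking} as $\fh=\fc\oplus\fw$. The bracket of a neutral vector with a shrinking vector is shrinking, so $[\fc,\fw]\subset\fw$. Choose an inner product on $\fh$ for which $\fc\perp\fw$ and $\pi$ is orthogonal on $\fc$. The corresponding right-invariant metric on $H$ descends to $M$. In the resulting trivialization $TM=M\times\fh$, the derivative of $\rho_0(\gamma)$ is $\pi(\gamma)$.

If $y$ is close to $x$, then $y=\exp(w)\exp(c)x$ for unique small $w\in\fw$ and $c\in\fc$. Both have norm at most $2d(x,y)$. We write $w=w(y,x)$ and $d_\perp(y,x)=|w(y,x)|$.

\begin{lemma}\label{lem:coords}
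Let $x,y,z\in M$ have mutual distances at most $r$, where $r$ is small. Then
\begin{equation}\label{eq:additive}
|w(z,x)-w(z,y)-w(y,x)|\le Cr\big(|w(z,y)|+|w(y,x)|\big).
\end{equation}
If $r$ is small enough, depending on $\gamma\in\Gamma$, then $w(\gamma y,\gamma x)=\pi(\gamma)w(y,x)$.
\end{lemma}

\begin{proof}
Write $y=\exp(w_1)\exp(c_1)x$ and $z=\exp(w_2)\exp(c_2)y$. Then
\[ z=\exp(w_2)\exp(w_1')\exp(c_2)\exp(c_1)x, \]
where $w_1'=\Ad(\exp c_2)w_1$ lies in $\fw$ and $|w_1'-w_1|\le Cr|w_1|$. Next, $\exp(w_2)\exp(w_1')=\exp(w)\exp(c)$ with $c\in\fc$ and $w=w_2+w_1'+O(|w_2||w_1'|)$ in $\fw$. Since $\fc$ is a subalgebra, $w=w(z,x)$. This proves \eqref{eq:additive}. The second assertion follows from \eqref{eq:affine}.
\end{proof}

In particular, on sets of diameter $r$ the function $d_\perp$ is symmetric and satisfies the triangle inequality, each up to a factor $1+O(r)$.

\section{Proof of Theorems \ref{thm:stable}, \ref{thm:leaf} and \ref{thm:linear}}\label{sec:main}

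\subsection{Construction of the endpoint map}\label{sec:endpoint}
We begin with Theorem \ref{thm:linear}. Uniqueness is immediate from the hypothesis on $\pi$, and by scaling we may assume that $\delta\le1$ and prove the bound $C_0$. Write $\pi=\sigma\kappa$ as in Theorem \ref{thm:super}, and define
\[ f(\gamma)=\pi(\gamma)z_{\gamma^{-1}},\qquad |v|_g=|\sigma(g)^{-1}v|\quad(g\in G). \]
Since $\kappa$ is bounded and commutes with $\sigma$, the norm $|v|_\gamma$ is uniformly comparable to $|\pi(\gamma)^{-1}v|$. The hypothesis on $(z_\gamma)$ therefore bounds $|f(\gamma s)-f(\gamma)|_\gamma$ uniformly. By Lemma \ref{lem:shrinking}, $\sigma$ has no trivial summand. After complexifying and projecting to the irreducible summands of $\sigma$, it suffices to prove the following.

\begin{proposition}\label{prop:linear}
Let $(\sigma,V)$ be a nontrivial irreducible finite-dimensional complex representation of $G$. There is $C>0$ such that, if $f\colon\Gamma\to V$ satisfies $|f(\gamma s)-f(\gamma)|_\gamma\le1$ for all $\gamma\in\Gamma$ and $s\in S$, then some $v\in V$ satisfies $|f(\gamma)-v|_\gamma\le C$ for all $\gamma\in\Gamma$.
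\end{proposition}

Extend $f$ measurably to $G$ by giving $g$ the value of $f$ at a nearest point of $\Gamma$. If $d(g,g')\le t$, then
\begin{equation}\label{eq:step}
|f(g)-f(g')|_g\le e^{C(D(g)+t+1)}.
\end{equation}
Indeed, the two chosen points of $\Gamma$ are joined in the Cayley graph by a path of length at most $C(D(g)+t+1)$, by \cite{LMR}. Every vertex $\gamma$ of this path lies within a comparable distance of $g$, and $|\cdot|_g\le Ce^{Cd(g,\gamma)}|\cdot|_\gamma$. Summing along the path gives \eqref{eq:step}.

Let $\lambda\ne0$ be the lowest restricted weight of $V$. As $-\lambda$ is dominant, it is a nonnegative combination of simple roots. Its coefficients are positive on all the simple roots of any factor of $G$ on which it is nonzero. Every factor has rank at least two, so at least two coefficients are positive. Therefore
\begin{equation}\label{eq:rank}
\lambda(Y_0)<0,\qquad\text{and}\qquad\lambda(Y_\alpha)<0\ \text{ for every simple root }\alpha.
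\end{equation}

For $Y=Y_0$ or $Y_\alpha$, let $V_Y$ be the eigenspace of $Y$ for its lowest eigenvalue $\lambda(Y)$. Let $q_Y\colon V\to V_Y$ be the projection along the other eigenspaces. The group $P_Y$ preserves $\ker q_Y$, so there is a representation $\tau_Y$ of $P_Y$ on $V_Y$ with $q_Y\sigma(p)=\tau_Y(p)q_Y$. For $Y=Y_0$ we write $V_\lambda$, $q$ and $\tau$. Thus $V_\lambda\cong V/\fu V$ is the lowest restricted weight space, and $q=q\circ q_{Y_\alpha}$. By highest weight theory, $V/\fu V$ is an irreducible $P$-module, and it determines $V$ among the irreducible finite-dimensional representations of $G$.

A \emph{$P_Y$-section} is a Borel map $F\colon G\to V_Y$ with $F(gp)=\tau_Y(p)^{-1}F(g)$ for all $g\in G$ and $p\in P_Y$.

\begin{lemma}\label{lem:endpoint}
For $Y=Y_0$ or $Y_\alpha$, and $g\in G_Y$, the limit
\[ F_Y(g)=\lim_{n\to\infty}q_Y\,\sigma(g)^{-1}f(ge^{nY}) \]
exists. Extended by zero, $F_Y$ is a $P_Y$-section. Moreover $F_{Y_0}=qF_{Y_\alpha}$ almost everywhere, for each simple root $\alpha$.
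\end{lemma}

\begin{proof}
For $u\in V$ we have
\begin{equation}\label{eq:decay}
|q_Y\sigma(g)^{-1}u|=e^{n\lambda(Y)}\,|q_Y\sigma(ge^{nY})^{-1}u|\le Ce^{n\lambda(Y)}|u|_{ge^{nY}}.
\end{equation}
By \eqref{eq:step}, consecutive terms of the sequence differ by at most $e^{n\lambda(Y)+o(n)}$. So the sequence converges, by \eqref{eq:rank}.

If $p\in P_Y$, then $gpe^{nY}$ stays at bounded distance from $ge^{nY}$. The same estimate shows that replacing $f(ge^{nY})$ by $f(gpe^{nY})$ does not change the limit. Hence $F_Y(gp)=\tau_Y(p)^{-1}F_Y(g)$.

Finally, suppose $g$ satisfies \eqref{eq:sublinear}. Divide the segment from $nY_0$ to $nY_\alpha$ in $\fa$ into $O(n)$ steps of length at most one. At each point $Y$ of the segment, $\lambda(Y)\le-cn$ for a fixed $c>0$, and $D(ge^Y)=o(n)$. Also $|q\sigma(g)^{-1}u|\le Ce^{\lambda(Y)}|u|_{ge^Y}$. Summing \eqref{eq:step} over the steps gives
\[ q\sigma(g)^{-1}\big(f(ge^{nY_0})-f(ge^{nY_\alpha})\big)\to0. \qedhere \]
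\end{proof}

We call $F_{Y_0}$ the \emph{endpoint map} of $f$. If $f$ is constant with value $v$, its endpoint map is almost everywhere equal to
\[ \Phi_v(g)=q\sigma(g)^{-1}v. \]

\subsection{Every endpoint map comes from a vector}
Let $\cS$ be the space of $P$-sections $F$, up to equality almost everywhere, such that for each simple root $\alpha$ there is a $P_\alpha$-section $F_\alpha$ with $F=qF_\alpha$ almost everywhere. The group $G$ acts on $\cS$ by left translation. By Lemma \ref{lem:endpoint}, all endpoint maps lie in $\cS$.

\begin{proposition}\label{prop:BW}
$\cS=\{\Phi_v:v\in V\}$.
\end{proposition}

This is a measurable form of the Borel--Weil theorem. Endpoint maps are not known to be locally integrable when $\Gamma$ has cusps, so we first have to show that the elements of $\cS$ are bounded on $K$. Let $K_\alpha=K\cap P_\alpha$, with Haar probability measure $\mu_\alpha$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots in a reduced expression for the longest element of the Weyl group.

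\begin{lemma}\label{lem:ac}
The measure $\mu=\mu_{\alpha_1}*\dots*\mu_{\alpha_r}$ is absolutely continuous with respect to Haar measure on $K$.
\end{lemma}

\begin{proof}
Since $K_\alpha/Z=P_\alpha/P$ is connected, $K_\alpha=K_\alpha^\circ Z$ and $P_\alpha=K_\alpha^\circ P$. The group $Z$ normalizes each $K_\alpha^\circ$. The Bruhat decomposition gives $G=P_{\alpha_1}\cdots P_{\alpha_r}$, so the product map
\[ K^\circ_{\alpha_1}\times\dots\times K^\circ_{\alpha_r}\longrightarrow G/P=K/Z \]
is onto. By Sard's theorem it is a submersion at some point. It is analytic with connected domain, so it is a submersion almost everywhere. The image of $\mu$ in $K/Z$ is the image of Haar measure under this map, and is therefore absolutely continuous. As $\mu$ is right $Z$-invariant, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:bounded}
Every $F\in\cS$ is essentially bounded on $K$, and $\|F\|_{L^\infty(K)}\le C\|F\|_{L^2(K)}$ with $C$ independent of $F$.
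\end{lemma}

\begin{proof}
The maps $\phi\colon K_\alpha\to V_\lambda$ of the form $\phi(l)=q\tau_{Y_\alpha}(l)^{-1}u$, with $u\in V_{Y_\alpha}$, make up a finite-dimensional space of continuous functions. Those of supremum norm one are equicontinuous. So there is $\epsilon>0$ such that, for every $\alpha$ and every such $\phi$,
\[ \mu_\alpha\{l:|\phi(l)|\ge\tfrac12\sup|\phi|\}\ge\epsilon. \]
Let $F\in\cS$. For almost every $k\in K$, the map $l\mapsto F(kl)$ agrees with the map $\phi$ given by $u=F_\alpha(k)$, both at $l=1$ and for $\mu_\alpha$-almost every $l$. Put $\Omega_t=\{k\in K:|F(k)|>t\}$. We obtain
\[ \mathbf 1_{\Omega_{2t}}(k)\le\epsilon^{-1}\int_{K_\alpha}\mathbf 1_{\Omega_t}(kl)\,d\mu_\alpha(l)\qquad\text{for almost every }k. \]
Applying this successively to $\alpha_1,\dots,\alpha_r$ gives
\[ \mathbf 1_{\Omega_{2^rt}}(k)\le\epsilon^{-r}\mu(k^{-1}\Omega_t)\qquad\text{for almost every }k. \]
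By Lemma \ref{lem:ac} there is $\eta>0$ such that sets of Haar measure less than $\eta$ have $\mu$-measure less than $\epsilon^r$. Thus, if $\Omega_t$ has Haar measure less than $\eta$, then $\Omega_{2^rt}$ is null. This is the case for large $t$, so $F$ is essentially bounded. By Chebyshev's inequality it is the case for every $t>\eta^{-1/2}\|F\|_{L^2(K)}$, which gives the estimate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:BW}]
We first bound $\dim\cS$, by an argument of Grothendieck \cite{Gr}. Let $F_1,\dots,F_m\in\cS$ be orthonormal in $L^2(K)$. Apply Lemma \ref{lem:bounded} to a countable dense set of linear combinations. It shows that for almost every $k$ the linear map $\C^m\to V_\lambda$, $a\mapsto\sum a_iF_i(k)$, has norm at most $C$. Hence $\sum|F_i(k)|^2\le C^2\dim V_\lambda$. Integrating over $K$ gives $m\le C^2\dim V_\lambda$.

So $\cS$ is a finite-dimensional representation of $G$. It is continuous, because translation is continuous for local convergence in measure. Left convolution with a suitable continuous bump function is then invertible on $\cS$. Since elements of $\cS$ are locally essentially bounded, they all have continuous representatives.

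Evaluation at the identity is now a $P$-equivariant map $\mathrm{ev}\colon\cS\to V_\lambda$, and $F(g)=\mathrm{ev}(g^{-1}\cdot F)$. Let $V'$ be an irreducible summand of $\cS$. Then $\mathrm{ev}$ does not vanish on $V'$, so it induces an isomorphism $V'/\fu V'\to V_\lambda$. Hence $V'\cong V$. By Schur's lemma we can choose this isomorphism to carry $\mathrm{ev}$ to $q$. This says that $V'=\{\Phi_v:v\in V\}$. As $V'$ was an arbitrary summand and $\cS\neq0$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear} and Theorem \ref{thm:linear}]
By Proposition \ref{prop:BW}, there is $v\in V$ with $F_{Y_0}=\Phi_v$ on a conull right $P$-invariant set. Fix $\gamma\in\Gamma$ and put $u=\sigma(\gamma)^{-1}(v-f(\gamma))$. For almost every $k\in K$,
\[ q\sigma(k)^{-1}u=F_{Y_0}(\gamma k)-q\sigma(\gamma k)^{-1}f(\gamma). \]
Write the right side as a telescoping sum along $\gamma,\ \gamma k,\ \gamma ke^{Y_0},\ \gamma ke^{2Y_0},\dots$. By \eqref{eq:step}, \eqref{eq:decay} and the $\Gamma$-invariance of $D$,
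\[ |q\sigma(k)^{-1}u|\le\Psi(k):=C\sum_{n\ge0}e^{n\lambda(Y_0)+CD(ke^{nY_0})}. \]
The function $\Psi$ depends on neither $\gamma$ nor $f$, and it is finite on $K\cap G_{Y_0}$. Fix a set $E\subset K$ of positive measure on which $\Psi$ is bounded. The seminorm
\[ u\mapsto\int_E|q\sigma(k)^{-1}u|\,dk \]
is a norm on $V$. Indeed, if it vanishes at $u$, then the analytic map $\Phi_u$ vanishes on $K$, hence on $G=KP$, and so $u=0$ by irreducibility. Therefore $|f(\gamma)-v|_\gamma=|u|$ is bounded by a constant independent of $\gamma$ and $f$.
\end{proof}

\subsection{Shadowing in $M$}
We return to the affine action $\rho_0$, with the notation of Section \ref{sec:coords}. A \emph{$(\delta,\eta)$-pseudo-orbit} is a family $(x_\gamma)_{\gamma\in\Gamma}$ in $M$ such that
\[ d(x_{s\gamma},sx_\gamma)\le\delta\qquad\text{and}\qquad d_\perp(x_{s\gamma},sx_\gamma)\le\eta \]
for all $s\in S$ and $\gamma\in\Gamma$. Let $C_0$ be the constant of Theorem \ref{thm:linear} for the representation of $\Gamma$ on $\fw$, and put $C_1=C_0+1$.

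\begin{lemma}\label{lem:local}
For each $R$ there is $\delta_R>0$ with the following property. If $0<\delta,\eta\le\delta_R$ and $(x_\gamma)$ is a $(\delta,\eta)$-pseudo-orbit, then there is $v\in\fw$ with $|v|\le C_1\eta$ such that the point $y=\exp(v)x_1$ satisfies $d_\perp(x_\gamma,\gamma y)\le C_1\eta$ for all $\gamma\in B_R$.
\end{lemma}

\begin{proof}
Suppose not, and take counterexamples $(x^n_\gamma)$ with $\delta_n,\eta_n\to0$. For fixed $\gamma$ we have $d(x^n_\gamma,\gamma x_1^n)\to0$, so for large $n$ we may define
\[ z^n_\gamma=\eta_n^{-1}w(x^n_\gamma,\gamma x^n_1). \]
Lemma \ref{lem:coords} gives $|z^n_{s\gamma}-\pi(s)z^n_\gamma|\le1+o(1)(1+|z^n_\gamma|)$. Since $z_1^n=0$, induction on word length shows that each sequence $(z^n_\gamma)_n$ is bounded. Pass to a subsequence along which they all converge. The limits satisfy $z_1=0$ and $|z_{s\gamma}-\pi(s)z_\gamma|\le1$.

By Theorem \ref{thm:linear} there is $v\in\fw$ with $|z_\gamma-\pi(\gamma)v|\le C_0$ for all $\gamma$. In particular $|v|\le C_0$. Put $y^n=\exp(\eta_nv)x_1^n$. By Lemma \ref{lem:coords} again,
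\[ \eta_n^{-1}w(x^n_\gamma,\gamma y^n)\longrightarrow z_\gamma-\pi(\gamma)v \]
for each $\gamma$. So $y^n$ has the required property for large $n$, a contradiction.
\end{proof}

Using Lemma \ref{lem:shrinking}, fix $R$ such that
\begin{equation}\label{eq:expansion}
\max_{\gamma\in B_R}|\pi(\gamma)w|\ge6C_1|w|\qquad\text{for all }w\in\fw.
\end{equation}

\begin{lemma}\label{lem:improve}
There is $C_2$ such that, for all small $\delta,\eta>0$, every $(\delta,\eta)$-pseudo-orbit $(x_g)$ lies pointwise within $C_1\eta$ of a $(\delta+C_2\eta,\eta/2)$-pseudo-orbit $(y_g)$.
\end{lemma}

\begin{proof}
For each $g\in\Gamma$, apply Lemma \ref{lem:local} with radius $R+1$ to the pseudo-orbit $(x_{\gamma g})_\gamma$. This gives a point $y_g$ with $d(y_g,x_g)\le C_1\eta$ and
\[ d_\perp(x_{\gamma g},\gamma y_g)\le C_1\eta\qquad(\gamma\in B_{R+1}). \]
The generators are Lipschitz, so $d(y_{sg},sy_g)\le\delta+C_2\eta$ for a fixed $C_2$.

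Let $\gamma\in B_R$. Both $\gamma y_{sg}$ and $\gamma sy_g$ are within $d_\perp$-distance $C_1\eta$ of $x_{\gamma sg}$. The mutual distances of these three points tend to zero uniformly with $\delta$ and $\eta$. By Lemma \ref{lem:coords},
\[ |\pi(\gamma)w(y_{sg},sy_g)|=d_\perp(\gamma y_{sg},\gamma sy_g)\le3C_1\eta. \]
Now \eqref{eq:expansion} gives $d_\perp(y_{sg},sy_g)\le\eta/2$.
\end{proof}

\begin{proposition}\label{prop:shadow}
There are $\delta_0,\epsilon_0,C_3>0$, with $C_3\delta_0\le\epsilon_0$, such that the following holds. Suppose that $d(x_{s\gamma},sx_\gamma)\le\delta\le\delta_0$ for all $s$ and $\gamma$. Then there is a unique family of vectors $u_\gamma\in\fw$ with $|u_\gamma|\le\epsilon_0$ such that the points $y_\gamma=\exp(u_\gamma)x_\gamma$ satisfy
\[ d_\perp(y_{s\gamma},sy_\gamma)=0\qquad(s\in S,\ \gamma\in\Gamma). \]
Moreover $|u_\gamma|\le C_3\delta$ for all $\gamma$.
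\end{proposition}

\begin{proof}
The family $(x_\gamma)$ is a $(\delta,2\delta)$-pseudo-orbit. Apply Lemma \ref{lem:improve} repeatedly. The second parameter is halved at each step, and the first never exceeds $(1+4C_2)\delta$. So the lemma continues to apply if $\delta_0$ is small. The resulting families converge to a family $(y'_\gamma)$ with $d(y'_\gamma,x_\gamma)\le4C_1\delta$ and $d_\perp(y'_{s\gamma},sy'_\gamma)=0$.

Since $[\fc,\fw]\subset\fw$, we can write $y_\gamma'=\exp(c_\gamma)\exp(u_\gamma)x_\gamma$ with $c_\gamma\in\fc$ and $u_\gamma\in\fw$ of size $O(\delta)$. Then $y_\gamma=\exp(u_\gamma)x_\gamma$ satisfies $d_\perp(y'_\gamma,y_\gamma)=0$. By Lemma \ref{lem:coords}, $(y_\gamma)$ is a solution.

For uniqueness, let $(y_g)$ and $(\bar y_g)$ be two solutions, and put $m=\sup_gd_\perp(\bar y_g,y_g)$. Take $\epsilon_0$ and $\delta_0$ small in terms of $R$. For $\gamma\in B_R$, induction on word length gives $d_\perp(y_{\gamma g},\gamma y_g)=0$, and likewise for $\bar y$. Hence
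\[ |\pi(\gamma)w(\bar y_g,y_g)|=d_\perp(\gamma\bar y_g,\gamma y_g)\le2\,d_\perp(\bar y_{\gamma g},y_{\gamma g})\le2m. \]
By \eqref{eq:expansion}, $m\le m/3$, so $m=0$. Thus $\bar y_g=\exp(c)y_g$ for a small $c\in\fc$, that is,
\[ \exp(\bar u_g)x_g=\exp\big(\Ad(\exp c)u_g\big)\exp(c)x_g. \]
Uniqueness of the coordinates of Section \ref{sec:coords} gives $c=0$ and $\bar u_g=u_g$.
\end{proof}

\subsubsection*{Conclusion of the proof of Theorems \ref{thm:leaf} and \ref{thm:stable}}
Let $\delta=d(\rho,\rho_0)\le\delta_0$. For $x\in M$, apply Proposition \ref{prop:shadow} to $x_\gamma=\rho(\gamma)x$, and define
\[ u(x)=u_1,\qquad\varphi(x)=\exp(u(x))x. \]
By uniqueness, $u_\gamma=u(\rho(\gamma)x)$ for all $\gamma$. Hence $d_\perp(\varphi(\rho(s)x),s\varphi(x))=0$. This is the equation of Theorem \ref{thm:leaf}, with $|u|$ and $|c_s|$ of size $O(\delta)$.

Suppose that $x_n\to x$. Every subsequential pointwise limit of the families $(u(\rho(\gamma)x_n))_\gamma$ is a solution for $x$. By uniqueness, $u(x_n)\to u(x)$. So $u$, $\varphi$ and $c_s$ are continuous. Finally, $\varphi$ is homotopic to the identity of the closed manifold $M$, so it is onto. This proves Theorem \ref{thm:leaf}. If $\fc=0$, then $c_s=0$ and we obtain Theorem \ref{thm:stable}. \qed

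\section{Unstable examples}\label{sec:examples}

In this section $\rho_0$ preserves orientation, has infinite image, and satisfies $\fc\ne0$. We regard $g\in\rho_0(\Gamma)$ as a diffeomorphism of $M$, and write $|g|$ for its word length in $\rho_0(\Gamma)$. Elements of every length exist.

Note that $\dim M\ge3$. Otherwise $\dim\fw\le1$, so $\fw=0$, and the unimodular group $H$ is abelian. Then $\Gamma$ acts by isometries on a circle or a flat torus, and its image is finite by property (T).

\subsection*{Pushing along neutral arcs}
The group does not stretch neutral arcs. So we can push points along many translates of one arc, by slowly varying amounts, and the resulting map almost commutes with the generators.

\begin{lemma}\label{lem:push}
Let $X_1,\dots,X_m\in\fc$ be nonzero, let $z_1,\dots,z_m\in M$, let $E\subset M$ be finite, and let $\eta>0$. There are an integer $R\ge1$, points $b_1,\dots,b_m\in M$, and a diffeomorphism $h$ of $M$ such that $\rho=h\rho_0h^{-1}$ has the following properties.
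\begin{enumerate}
\item $d(\rho,\rho_0)<\eta$.
\item $h$ fixes $gx$ whenever $x\in E$ and $|g|\le R$.
\item If $|g|\le R$, then $hgh^{-1}(b_i)$ is within $\eta$ of $g\exp(t(g)X_i)z_i$, where $t(g)=1-|g|/R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $R>2\max_i|X_i|/\eta$.

\smallskip\noindent\textbf{Step 1: Arcs with disjoint translates.}
Let $g\ne1$. By \eqref{eq:affine}, $g$ is linear in exponential coordinates at each of its fixed points. So $\Fix(g)$ is either empty or a closed submanifold of positive codimension, with tangent space $\ker(\pi(g)-1)$. If $\pi(g)X_i=X_i$, then $\Fix(g)$ is invariant under the flow of $X_i$.

If $\pi(g)X_i\neq X_i$, we claim that the codimension is at least two. The diffeomorphism $g$ preserves orientation and has constant Jacobian, so $\det\pi(g)=1$. If $\pi(g)-1$ had rank one, then $\pi(g)$ would be unipotent. Being orthogonal on $\fc$, it would fix $X_i$. This proves the claim.

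Move $z_i$ slightly to a point $z_i'$ fixed by no $g$ with $0<|g|\le2R$. Then the arc $t\mapsto\exp(tX_i)z_i'$, $0\le t\le1$, meets the fixed sets of these elements only when they have codimension at least two. A $C^1$-small perturbation makes it miss all of them. Since $\dim M\ge3$, a further general position perturbation gives embedded arcs $\beta_i\colon[0,1]\to M$ such that
\begin{itemize}[leftmargin=*]
\item the arcs $g\beta_i$, for $|g|\le R$ and $1\le i\le m$, are pairwise disjoint and miss the finite set $\bigcup_{|g|\le R}gE$;
\item for $|g|\le R$ and $0\le t\le1$, the point $g\beta_i(t)$ is within $\eta$ of $g\exp(tX_i)z_i$, and $|\pi(g)\beta_i'(t)|<2|X_i|$.
\end{itemize}
For the last inequality we used that $|\pi(g)X_i|=|X_i|$.

\smallskip\noindent\textbf{Step 2: The push.}
Choose thin open neighborhoods $T_i$ of the arcs $\beta_i$, so that the sets $gT_i$ still have the first property above. Let $\xi_i$ be a smooth vector field with compact support in $T_i$ that has $\beta_i$ as an integral curve and satisfies $|\pi(g)\xi_i|\le2|X_i|$ for $|g|\le R$. Let $\psi_i^t$ be its flow. Define
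\[ h=g\circ\psi_i^{t(g)}\circ g^{-1}\quad\text{on }gT_i\qquad(|g|\le R), \]
and let $h$ be the identity elsewhere. Then (2) holds. Put $b_i=\beta_i(1)=h(\beta_i(0))$. Then $hgh^{-1}(b_i)=g\beta_i(t(g))$, which gives (3).

Let $s\in S$. Suppose $p\in T_i$ and $|g|,|sg|\le R$. Then
\[ hsh^{-1}(gp)=sg\,\psi_i^{t(sg)-t(g)}(p), \]
and this point is within $2|X_i|/R<\eta$ of $sgp$. For every point $y$ not of this form $gp$, neither $y$ nor $sy$ lies in a set $gT_i$ with $|g|<R$. Since $t(g)=0$ for $|g|=R$, it follows that $hsh^{-1}(y)=sy$. This proves (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unstable}(1)]
Choose $r_0>0$ such that for each $x\in M$ the map $v\mapsto\exp(v)x$ is a $2$-bi-Lipschitz embedding of the $r_0$-ball of $\fh$. Let $L=\max_{s\in S}\|\pi(s)\|$. Fix $z\in M$ and a nonzero $X\in\fc$ with $|X|\le r_0/(4L)$, and put $\epsilon=|X|/10$. For any $\eta\le\epsilon$, let $\rho$, $R$ and $b$ be given by Lemma \ref{lem:push}. We show that no semi-conjugacy $\varphi$ from $\rho$ to $\rho_0$ is within $\epsilon$ of the identity.

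Suppose there is one, and put $p=\varphi(b)$. For $|g|\le R$ we have
\begin{equation}\label{eq:track}
d\big(gp,\ \exp(t(g)\pi(g)X)\,gz\big)\le2\epsilon.
\end{equation}
In particular $d(gp,gz)\le|X|+2\epsilon$. Taking $g=1$, we can write $p=\exp(v)z$ with $|v-X|\le4\epsilon$.

We claim that $|\pi(g)v|\le r_0/L$ for $|g|\le R$. This holds for $g=1$. If it holds for $g$ and $|sg|\le R$, then $|\pi(sg)v|\le r_0$. By \eqref{eq:affine},
\[ |\pi(sg)v|\le2d(sgp,sgz)\le4|X|\le r_0/L, \]
which proves the claim.

Now take $|g|=R$. Then $t(g)=0$, so \eqref{eq:track} gives $|\pi(g)v|\le4\epsilon$. But $\pi(g)$ preserves the norm of the $\fc$-component of $v$, which is at least $|X|-4\epsilon=6\epsilon$. This is a contradiction.
\end{proof}

\subsection*{Limits of conjugates}
The actions just used are conjugate to $\rho_0$, though not by a map near the identity. To lose the semi-conjugacy altogether, we pass to a generic limit of them.

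\begin{proof}[Proof of Theorem \ref{thm:unstable}(2)]
By Lemma \ref{lem:shrinking}, $\fh$ has a basis in which every vector is neutral or shrinking. Since $M$ is compact and connected, there is $N$ such that any two points are joined by a chain $x_0,\dots,x_N$ in which $x_i=\exp(X_i)x_{i-1}$ and each $X_i$ is a multiple of a basis vector.

Given an action $\rho$, call two points \emph{$k$-linked} if there are points $a$ and $b$ at distance less than $1/k$ from them, respectively, and $\gamma\in\Gamma$, with $d(\rho(\gamma)a,\rho(\gamma)b)<1/k$. Let $\mathcal A$ be the closure of the conjugacy class of $\rho_0$ in $\Hom(\Gamma,\Homeo(M))$. It is a complete metric space, because $S$ is symmetric. For $x,y\in M$ and $k\ge1$, let $\mathcal O(x,y,k)$ be the set of $\rho\in\mathcal A$ for which $x$ and $y$ are joined by a chain of $N$ steps with consecutive points $k$-linked. This set is open.

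We claim that it is also dense. Consider a conjugate $\theta\rho_0\theta^{-1}$, where $\theta\in\Homeo(M)$, and let $\eta>0$. Join $\theta^{-1}x$ to $\theta^{-1}y$ by a chain $(x_i)$ as in the first paragraph. For each shrinking $X_i$, equation \eqref{eq:affine} provides $g_i$ with $d(g_ix_{i-1},g_ix_i)<\eta$. Let $E$ consist of the points of the chain together with these points $g_ix_{i-1}$ and $g_ix_i$. Apply Lemma \ref{lem:push} to $E$ and to the nonzero neutral $X_i$, with $z_i=x_{i-1}$.

For a shrinking step, $hg_ih^{-1}$ moves $x_{i-1}$ and $x_i$ to points less than $\eta$ apart. For a neutral step, $b_i$ is within $\eta$ of $x_i$. If $|g|=R$, then $hgh^{-1}$ moves $b_i$ to within $\eta$ of $gx_{i-1}=hgh^{-1}(x_{i-1})$. Since $\theta$ is uniformly continuous, for small $\eta$ the action $\theta h\rho_0h^{-1}\theta^{-1}$ lies in $\mathcal O(x,y,k)$ and is as close as we like to $\theta\rho_0\theta^{-1}$. This proves the claim.

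By the Baire category theorem, there are actions $\rho$ arbitrarily close to $\rho_0$ that lie in $\mathcal O(x,y,k)$ for all $k$ and all $x,y$ in a countable dense set. Let $\psi$ be an isometric factor of such a $\rho$, with modulus of continuity $\omega$. The images under $\psi$ of two $k$-linked points are at distance at most $3\omega(1/k)$. Hence $d(\psi(x),\psi(y))\le3N\omega(1/k)$ for all $k$, and $\psi$ is constant.

If $\rho_0$ has a nonconstant isometric factor, composing it with a semi-conjugacy from $\rho$ to $\rho_0$ would give one for $\rho$. So there is no such semi-conjugacy.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iff}]
The first equivalence combines Theorems \ref{thm:stable} and \ref{thm:unstable}. If $X\in\fc$, then the orbits of $x$ and $\exp(X)x$ stay within $|X|$ of each other, so an expansive action has $\fc=0$. Conversely, if $\fc=0$, the uniqueness statement of Proposition \ref{prop:shadow}, applied to a true orbit, says that $\rho_0$ is expansive.
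\end{proof}

\section{Global semi-conjugacies to nilmanifolds}\label{sec:global}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Let $p_*\colon\pi_1X\to\Lambda$ be the given homomorphism. Write $\gamma x$ for the lifted action on $\widetilde X$, and $\rho_0(\gamma)$ also for the automorphism of $H$. We must find a continuous map $p\colon\widetilde X\to H$ such that
\[ p(\ell x)=p(x)\,p_*(\ell)^{-1}\quad(\ell\in\pi_1X),\qquad p(\gamma x)=\rho_0(\gamma)p(x)\quad(\gamma\in\Gamma). \]
We use induction on the nilpotency class, starting from the trivial group.

Let $W$ be the last nontrivial term of the lower central series of $H$. It is a central, $\Gamma$-invariant vector group, and the image of $\Lambda$ in $H/W$ is a lattice. The representation $\pi$ of $\Gamma$ on $W$ has no nonzero neutral vector. Neither does the representation on the Lie algebra of $H/W$, by Lemma \ref{lem:shrinking}, because it is spanned by shrinking vectors. By induction there is a map $\bar p\colon\widetilde X\to H/W$ satisfying both equations.

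Lifts of $\bar p$ to $H$ that satisfy the first equation are sections of a bundle over $X$ with contractible fiber $W$. Choose a continuous one, $p_0$, and define $c(\gamma,x)\in W$ by
\[ p_0(\gamma x)=c(\gamma,x)\cdot\rho_0(\gamma)p_0(x). \]
Since $p_*$ is equivariant, $c(\gamma,\cdot)$ is invariant under deck transformations. It is therefore bounded for each $\gamma$. In additive notation,
\begin{equation}\label{eq:cocycle}
c(\gamma'\gamma,x)=c(\gamma',\gamma x)+\pi(\gamma')c(\gamma,x).
\end{equation}
Taking $\gamma'\in S$ shows that $z_\gamma=c(\gamma,x)$ satisfies the hypothesis of Theorem \ref{thm:linear}, with $\delta$ independent of $x$. So there is a unique $v(x)\in W$ such that $|c(\gamma,x)-\pi(\gamma)v(x)|\le C_0\delta$ for all $\gamma$.

The map $v$ is bounded and has closed graph, so it is continuous. By uniqueness it is invariant under deck transformations. Uniqueness and \eqref{eq:cocycle} also give
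\[ \pi(\gamma)v(x)=v(\gamma x)+c(\gamma,x). \]
It follows that $p(x)=v(x)\cdot p_0(x)$ satisfies both equations.
\end{proof}

\section{Further questions}\label{sec:questions}

\subsection{On neutral directions}
Corollary \ref{cor:iff} concerns semi-conjugacies near the identity. If arbitrary semi-conjugacies are allowed, Theorem \ref{thm:unstable}(2) does not cover actions such as that of $\mathrm{Sp}(2n,\Z)$ on a Heisenberg nilmanifold. There the center is neutral, but all isometric factors are constant.

\begin{question}
Can an affine action with infinite image and $\fc\neq0$ be locally semi-rigid?
\end{question}

Lemma \ref{lem:push} needs translates of an arc that are far apart in the word metric, so it says nothing about actions with finite image.

\begin{question}
Is the trivial action of $\Gamma$ on a closed manifold topologically stable?
\end{question}

\subsection{On rank one factors}
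Suppose $\Gamma$ is an irreducible lattice in a product of rank one groups. If a summand of the linear part factors through one of them, then its lowest weight is a multiple of a simple root, and \eqref{eq:rank} fails. Our argument then puts no constraint on the endpoint map in that direction.

\begin{question}
Is the standard action of $\SL(2,\Z[\sqrt2])$ on $\T^4$ topologically stable? More generally, does Theorem \ref{thm:stable} hold for all irreducible lattices in groups of real rank at least two?
\end{question}

\end{document}
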